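# Decoupling random walks on groups: noise sensitivity and entropy on the Grigorchuk group

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the conjecture of Benjamini and Brieussel that the first Grigorchuk group is $\ell^1$-noise sensitive. This follows from general inequalities that bound the dependence between a random walk and its noised copy in terms of entropy. The inequalities also prove their entropy conjecture for aperiodic walks on groups with finite abelianization. We answer negatively their question whether a Liouville walk with no virtual homomorphism onto $\mathbb Z$ must be $\ell^1$-noise sensitive. Finally, we show that simple random walk on the Grigorchuk group has entropy of order exactly $\sqrt n$.

## 1. Introduction

Throughout, $\mu$ is a finitely supported probability measure on a group $\Gamma$. It is not a point mass, and its support generates $\Gamma$ as a semigroup. Let $X_n$ be the $\mu$-random walk, $\mu_n$ its law, and $h_n=H(X_n)$ its entropy. The increments of $h_n$ are nonincreasing, and the walk is Liouville if and only if $h_n=o(n)$ [KV].

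Fix $\rho\in(0,1)$. Resample each step independently with probability $\rho$, and call the new product $Y_n$. Let $\pi_n$ be the law of $(X_n,Y_n)$. Following [BB], the walk is

- **$\ell^1$-noise sensitive** if $\|\pi_n-\mu_n\otimes\mu_n\|_1\to0$ for every $\rho$;
- **entropy noise sensitive** if the mutual information satisfies $I(X_n;Y_n)=o(h_n)$ for every $\rho$.

### Previous results

Benjamini and Brieussel [BB] showed that an $\ell^1$-noise sensitive walk is Liouville and that its group has no homomorphism onto $\mathbb Z$. They proved entropy noise sensitivity for abelian groups and for a walk on $(\mathbb Z/2)\wr\mathbb Z$. They posed three problems.

- *Question 1.5.* Is a Liouville walk $\ell^1$-noise sensitive if no finite-index subgroup maps onto $\mathbb Z$?
- *Conjecture 1.6.* The first Grigorchuk group $G=\langle a,b,c,d\rangle$ is $\ell^1$-noise sensitive.
- *Conjecture 1.7.* A walk is entropy noise sensitive if and only if it is Liouville.

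Examples of $\ell^1$-noise sensitive walks were found on the infinite dihedral group [BB] and on affine Weyl groups [T]. Brieussel and Tanaka [BT] then treated all aperiodic walks with finite second moment on virtually abelian groups with no homomorphism onto $\mathbb Z$. To my knowledge, every previously known example is virtually abelian.

For the entropy of $G$, the upper bound $O(\sqrt n)$ is known; see [BE, Corollary 6.3] and [AAMV, Theorem 2]. The best lower bound I know is $n^{1/3}$, which follows from the exponential lower bound on the Følner function [EZ]. Amir [A] singles out $G$ as a group for which good entropy bounds are hard to obtain.

### New results

Let $q=\gcd\{n\ge1:\mu_n(e)>0\}$ and $\Gamma_0=\bigcup_j\operatorname{supp}\mu_{qj}$. Then $\Gamma_0$ is a subgroup of index $q$, and each finite subset of it lies in $\operatorname{supp}\mu_{qj}$ for all large $j$. Our hypothesis is

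**(T)** $\quad\Gamma_0$ has no homomorphism onto $\mathbb Z$.

For aperiodic walks, (T) says that $\Gamma$ has finite abelianization. It always holds on torsion groups.

**Theorem 1.** Assume (T). There is $C=C(\mu,\rho)$ such that, for all $n\ge1$ and all $f,g:\Gamma\to\mathbb R$:

(a) $\displaystyle |\operatorname{Cov}(f(X_n),g(Y_n))|\le C\,\frac{h_n}{n}\sqrt{\operatorname{Var}f(X_n)\operatorname{Var}g(Y_n)}$;

(b) $\displaystyle I(X_n;Y_n)\le C\,\frac{h_n^2}{n}$;

(c) $\displaystyle \|\pi_n-\mu_n\otimes\mu_n\|_1^2\le C\,\frac{h_n}{n}\sum_{r=1}^n\Big(\frac{h_r}{r}\Big)^2$.

**Corollary 2.**

1. If (T) holds and $h_n=o(n^{2/3})$, the walk is $\ell^1$-noise sensitive.
2. If balls of radius $r$ in $\Gamma$ have size $\exp(o(r^{4/5}))$, the walk is $\ell^1$-noise sensitive if and only if (T) holds. In particular, **Conjecture 1.6 holds for every $\mu$ on $G$**, symmetric or not.
3. Conjecture 1.7 holds under (T). For every walk, $\ell^1$-noise sensitivity implies entropy noise sensitivity.
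4. The supremum over $f,g$ of the correlation of $f(X_n)$ and $g(Y_n)$ tends to $0$ if and only if the walk is Liouville and satisfies (T).

Part 2 covers all virtually nilpotent groups. Part 1 covers symmetric walks on the infinite simple groups arising from Sturmian subshifts, where $h_n=O(\sqrt n\log^{3/2}n)$ by [MB, Theorem 1.2].

By part 4, the two known obstructions are the only ones that correlations detect. Total variation detects a third.

**Theorem 3.** There is a symmetric aperiodic Liouville walk, on a group with no finite-index subgroup mapping onto $\mathbb Z$, such that $\|\pi_n-\mu_n\otimes\mu_n\|_1\to2$ for every $\rho\le1/2$. Thus Question 1.5 has a negative answer.

The method also applies to problems in which no noise appears.

**Theorem 4.** For every probability measure on $G$ with support $\{a,b,c,d\}$, we have $h_n\asymp\sqrt n$.

Conjecture 1.7 is not settled here for walks that fail (T).

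### Method

The key idea of [BT] is that the average of a periodic gradient over a finite quotient is a homomorphism, given by the transfer. Without homomorphisms onto $\mathbb Z$ this average vanishes, so the cross-covariance of two coupled walks vanishes too.

We replace the average over a finite quotient by an average over a long stretch of the walk. The averaged gradient of an *arbitrary* function is then an approximate homomorphism, so (T) forces it to be small. Averaging on both sides of a step makes the error quadratic. No limit theorem is needed.

For the word length, one-sided averaging appears in [KL, EK]. Bounding gradients by entropy increments is a technique from [EK, BDKY].

## 2. An approximate transfer

We write $\lesssim$ for inequality up to a constant depending only on $\mu$ and $\rho$. Convolution is written as a product, $g$ also denotes the point mass at $g$, and $\langle\Phi,P\rangle=\sum_x\Phi(x)P(x)$. In Sections 2 and 3, all random variables take finitely many values.

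The Hellinger distance $\Delta(P,P')=\|\sqrt P-\sqrt{P'}\|_2$ is invariant under translations and is contracted by convolution. Cauchy–Schwarz gives

$$\langle\Phi,P-P'\rangle^2\le2\Delta(P,P')^2\,\langle\Phi^2,P+P'\rangle,\tag{1}$$

$$\langle\Phi,(P-P')(Q-Q')\rangle^2\le4\Delta(P,P')^2\Delta(Q,Q')^2\,\langle\Phi^2,(P+P')(Q+Q')\rangle.\tag{2}$$

Let $Z,T$ be random variables. Let $P$ be the law of $T$, let $P_z$ be its law given $Z=z$, and let $\theta$ be the smallest atom of $Z$. Relative entropy $D$ satisfies $\Delta^2\le D\le\chi^2$. The first inequality gives

$$\Delta(P_z,P_{z'})^2\le4I(Z;T)/\theta.\tag{3}$$

The second gives

$$\langle\Phi,P_z-P_{z'}\rangle^2\le\delta\langle\Phi^2,P\rangle\ \text{ for all }\Phi,z,z'\quad\Longrightarrow\quad I(Z;T)\le\delta.\tag{4}$$

Indeed, averaging over $z'$ and taking $\Phi=P_z/P-1$ shows that $\chi^2(P_z\|P)\le\delta$.

**Lemma 5.** Assume (T). There is a multiple $k$ of $q$ such that $S=\operatorname{supp}\mu_k$ contains $e$ and every $\varphi:S\to\mathbb R$ satisfies

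$$\max_{w\in S}|\varphi(w)-\varphi(e)|\lesssim\max_{u,v,uv\in S}|\varphi(uv)-\varphi(u)-\varphi(v)+\varphi(e)|.$$

*Proof.* Choose a multiple $\ell$ of $q$ such that $S_1=\operatorname{supp}\mu_\ell$ contains $e$ and a symmetric generating set of $\Gamma_0$. Let $E_j$ be the space of functions on $S_1^j=\operatorname{supp}\mu_{j\ell}$ with $\varphi(uv)=\varphi(u)+\varphi(v)$ whenever $u,v,uv\in S_1^j$.

Such a function is determined by its restriction to $S_1$. These restrictions form a decreasing sequence of subspaces of $\mathbb R^{S_1}$. An element of their intersection extends to a homomorphism $\Gamma_0\to\mathbb R$, which is zero by (T). Hence $E_j=0$ for some $j$.

Take $k=j\ell$. Both sides of the asserted inequality are then norms on the finite-dimensional space $\mathbb R^S/\text{constants}$. ∎

**Proposition 6.** Assume (T), and take $k,S$ from Lemma 5. Let $U,W,V$ be independent and $\Gamma$-valued, with $W\sim\mu_k$. With constants independent of $U$, $V$ and $\Phi:\Gamma\to\mathbb R$:

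(i) $\displaystyle\max_{w\in S}\big(\mathbb E\Phi(wV)-\mathbb E\Phi(V)\big)^2\lesssim I(W;WV)\;\mathbb E\operatorname{Var}(\Phi(WV)\mid V)$, and likewise with the order of the products reversed;

(ii) $I(W;UWV)\lesssim I(W;UW)\,I(W;WV)$.

*Proof.* Let $\lambda,\lambda'$ be the laws of $U,V$, and let $u,v,uv\in S$.

(i) Put $\varphi(w)=\mathbb E\Phi(wV)$ and $\Psi(y)=\Phi(uy)-\Phi(y)$. Then

$$\varphi(uv)-\varphi(u)-\varphi(v)+\varphi(e)=\langle\Psi,v\lambda'-\lambda'\rangle.$$

By (1) and (3), its square is $\lesssim I(W;WV)\,\mathbb E[\Psi(vV)^2+\Psi(V)^2]$. Each of $\Psi(vV)$ and $\Psi(V)$ is a difference of two values $\Phi(wV)$ with $w\in S$, so its square is $\lesssim\operatorname{Var}(\Phi(WV)\mid V)$. Apply Lemma 5. The reversed statement is symmetric.

(ii) Put $\varphi(w)=\mathbb E\Phi(UwV)$. Then

$$\varphi(uv)-\varphi(u)-\varphi(v)+\varphi(e)=\langle\Phi,(\lambda u-\lambda)(v\lambda'-\lambda')\rangle.$$

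We have $\lambda w\lambda'\lesssim\lambda\mu_k\lambda'$ for $w\in S$. By (2) and (3), the square of the last display is therefore $\lesssim I(W;UW)\,I(W;WV)\,\mathbb E\Phi(UWV)^2$. Apply Lemma 5 and then (4). ∎

## 3. Proof of Theorem 1

**Lemma 7.** Let $(W_j,\omega_j)$ be i.i.d. pairs with $W_j\in\Gamma$, and put $U_j=W_1\cdots W_j$. Suppose that $\omega_j$ takes a distinguished value, called *blank*, with probability $p>0$. Let $W^\circ$ be independent of all the pairs and have the law of $W_1$ given that $\omega_1$ is blank. Define

$$\eta_j=I(W^\circ;U_{j-1}W^\circ\mid\omega_{<j}).$$

Then $\eta_j$ is nonincreasing and $\sum_{j\le m}\eta_j\le H(U_m)/p$. Moreover, for $j\le m$,

$$I(\omega_j;U_m\mid\omega_{<j})\le I(W_j;U_m\mid\omega_{<j}).\tag{5}$$

*Proof.* By data processing,

$$\eta_{j+1}\le I(W^\circ;\,W_1,\ W_2\cdots W_jW^\circ\mid\omega_{\le j})=\eta_j.$$

Put $H_j=H(U_j\mid\omega_{\le j})$, so that $\eta_j=H(U_{j-1}W^\circ\mid\omega_{<j})-H_{j-1}$. Convolution does not decrease entropy. Separating the case where $\omega_j$ is blank therefore gives $H_j\ge H_{j-1}+p\eta_j$. Sum this and use $H_m\le H(U_m)$.

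Finally, given $\omega_{<j}$, the sequence $\omega_j,W_j,U_m$ is a Markov chain. This gives (5). ∎

First let $n=km$, with $k$ from Lemma 5. Write $X=X_n$, $Y=Y_n$ and $\nu=\mu_k$. Divide the steps into $m$ blocks of length $k$. Let $W_j$ be the product of the original steps in block $j$.

For each step of block $j$, let $\omega_j$ record whether it is resampled and, if it is not, its value. Call $\omega_j$ blank if all $k$ steps are resampled. Then $p=\rho^k$ and $W^\circ\sim\nu$. Given $\omega=(\omega_j)_{j\le m}$, the variables $X$ and $Y$ are independent and have the same law.

Put $\varepsilon_r=H(\nu^{r+1})-H(\nu^r)$. For independent $W\sim\nu$ and $V\sim\nu^r$, this equals both $I(W;WV)$ and $I(W;VW)$. The sequence $\varepsilon_r$ is nonincreasing, and $\sum_{r<m}\varepsilon_r=h_n$.

### Mutual information

Apply Proposition 6(ii) conditionally on $\omega_{<j}$, and use (5):

$$I(\omega_j;X\mid\omega_{<j})\lesssim\eta_j\,\varepsilon_{m-j}.\tag{6}$$

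The two factors are oppositely ordered in $j$. The chain rule and Chebyshev's sum inequality give

$$I(X;Y)\le I(X;\omega)\lesssim\frac1m\sum_{j\le m}\eta_j\sum_{r<m}\varepsilon_r\lesssim\frac{h_n^2}{n}.\tag{7}$$

### Total variation

Fix $f:\Gamma\times\Gamma\to[-1,1]$. Let $\sigma_j$ be the law of $W_j$ given $\omega_j$, so that $\mathbb E\sigma_j=\nu$. For $0\le j\le m$ define

$$F_j(x,v)=\sum_u(\sigma_1\cdots\sigma_j)(u)\,f(x,uv),$$

$$M_j(x)=\langle F_j(x,\cdot),\nu^{m-j}\rangle,\qquad\Psi_j(x)=\langle F_j(x,\cdot)^2,\nu^{m-j}\rangle\in[0,1].$$

Then $\mathbb EM_m(X)=\langle f,\pi_n\rangle$ and $\mathbb EM_0(X)=\langle f,\mu_n\otimes\mu_n\rangle$.

With fresh independent variables $W\sim\nu$ and $V\sim\nu^{m-j}$, put

$$\varphi_j(x,w)=\mathbb E_VF_{j-1}(x,wV),\qquad\psi_j(x,w)=\mathbb E_V\big[F_{j-1}(x,wV)^2\big],$$

$$A_j(x)=\mathbb E_V\operatorname{Var}_WF_{j-1}(x,WV).$$

These depend on $\omega$ only through $\omega_{<j}$. Since $F_j(x,v)=\sum_w\sigma_j(w)F_{j-1}(x,wv)$,

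$$M_j(x)-M_{j-1}(x)=\langle\varphi_j(x,\cdot),\sigma_j-\nu\rangle,\tag{8}$$

$$\Psi_j(x)-\Psi_{j-1}(x)\le\langle\psi_j(x,\cdot),\sigma_j-\nu\rangle-\mathbf 1_{\{\omega_j\text{ blank}\}}A_j(x).\tag{9}$$

Inequality (9) is Jensen's inequality, with the variance term kept when $\omega_j$ is blank.

By Proposition 6(i), the oscillations of $\varphi_j(x,\cdot)$ and $\psi_j(x,\cdot)$ on $S$ are $\lesssim\sqrt{\varepsilon_{m-j}A_j(x)}$. For $\psi_j$ we use that $\operatorname{Var}(F^2)\le4\operatorname{Var}F$ when $|F|\le1$.

Substitute $x=X$ in (8) and (9) and take expectations. In the pairings we may replace $\sigma_j$ by $\bar\sigma_j=\mathbb E[\sigma_j\mid X,\omega_{<j}]$. By Pinsker's inequality and (6),

$$\mathbb E\|\bar\sigma_j-\nu\|_1^2\le2I(\omega_j;X\mid\omega_{<j})\lesssim\eta_j\varepsilon_{m-j}.$$

So the expectation of each pairing is $O\big(\sqrt{\eta_j\varepsilon_{m-j}^2\,\mathbb EA_j(X)}\big)$. Also, the event that $\omega_j$ is blank is independent of $(X,\omega_{<j})$.

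Put $A=\sum_j\mathbb EA_j(X)$ and $K=\sum_j\eta_j\varepsilon_{m-j}^2$. Summing over $j$ and using Cauchy–Schwarz gives

$$|\langle f,\pi_n-\mu_n\otimes\mu_n\rangle|\lesssim\sqrt{KA},\qquad pA\lesssim1+\sqrt{KA}.$$

The second inequality implies $A\lesssim1+K$. Since the $\ell^1$-distance is at most $2$, we conclude that

$$\|\pi_n-\mu_n\otimes\mu_n\|_1^2\lesssim\min\{1,K(1+K)\}\lesssim K\lesssim\frac{h_n}{n}\sum_{r<m}\varepsilon_r^2.$$

The last step is Chebyshev's sum inequality again. As $\varepsilon_r\le h_{k(r+1)}/(r+1)$, this is (c).

### Correlations

Let $F=f(W_1\cdots W_m)$, and let $\mathbb E_i$ average over $W_i$. The Hoeffding decomposition is the orthogonal sum $F=\sum_{J\subset[1,m]}F_J$, where

$$F_J=\prod_{i\in J}(1-\mathbb E_i)\prod_{i\notin J}\mathbb E_i\,F.$$

Define a measure on nonempty sets by $Q(J)=\mathbb EF_J^2$. Its total mass is $\operatorname{Var}F$.

We claim that, for $L\subset[1,j-1]$ and $0\le r\le m-j$,

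$$Q\{J:J\cap[1,j+r]=L\cup\{j\}\}\lesssim\varepsilon_r\,Q\{J:J\cap[1,j]=L\cup\{j\}\}.\tag{10}$$

The function $\sum_{J\cap[1,j-1]=L}F_J$ is obtained from $F$ by operators acting only on $W_1,\dots,W_{j-1}$. Fix the variables with indices outside $[j,j+r]$. The function then has the form $\Phi(W_jV)$, with $V=W_{j+1}\cdots W_{j+r}$. The two masses in (10) are the expectations of $\operatorname{Var}_{W_j}\mathbb E_V\Phi(W_jV)$ and $\mathbb E_V\operatorname{Var}_{W_j}\Phi(W_jV)$. Thus (10) follows from Proposition 6(i).

Fix $t\ge1$, and sum (10) over all $j$, $r$ and $|L|<t$. A set $J$ with $1\le|J|\le t$ is counted $m+1-\min J$ times on the left. For each $r$, any set is counted at most $t$ times on the right. Hence

$$\sum_{1\le|J|\le t}(m+1-\min J)\,Q(J)\lesssim t\,h_n\operatorname{Var}F.$$

Reversing the order gives the same bound with weight $\max J$. Adding the two, we get $Q\{|J|\le t\}\lesssim t(h_n/n)\operatorname{Var}F$.

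If $\varphi(W_j)$ has mean zero, then $\mathbb E[\varphi(W_j)\mid\omega_j]$ vanishes on the blank event, which is independent of $W_j$. Conditioning on $\omega_j$ therefore multiplies the squared norm by at most $1-p$. Tensorizing,

$$\operatorname{Var}\mathbb E[F\mid\omega]\le\sum_{J\neq\emptyset}(1-p)^{|J|}Q(J)=\sum_{t\ge1}p(1-p)^tQ\{|J|\le t\}\lesssim\frac{h_n}{n}\operatorname{Var}F.\tag{11}$$

Conditional independence and Cauchy–Schwarz give (a).

### General $n$

Since $h_n\ge h_1>0$, we may assume $n\ge k$. Put $m=\lfloor n/k\rfloor$ and write $X_n=X_{km}R$, $Y_n=Y_{km}R'$. Then

$$I(R;X_n)=h_n-h_{km}\le kh_n/n.$$

For (b), use $I(X_n;Y_n)\le I(X_n;R,\omega)=I(X_n;R)+I(X_{km};\omega)$ and (7).

For (c), first replace $(X_{km},Y_{km})$ by an independent pair. By Pinsker's inequality, the remaining error is at most $2\mathbb E\|\mu_{km}R-\mu_n\|_1\lesssim\sqrt{h_n/n}$.

For (a), inequalities (1) and (3) give $\operatorname{Var}\mathbb E[f(X_n)\mid R]\lesssim(h_n/n)\operatorname{Var}f(X_n)$. Applying (11) for each value of $R$ gives the same bound for $\operatorname{Var}\mathbb E[f(X_n)\mid\omega,R]$. The same holds for $g(Y_n)$ and $R'$. Conclude by conditional independence given $(\omega,R,R')$. ∎

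## 4. Proof of Corollary 2

We first recall the two obstructions of [BB] in the following form. *If (T) or the Liouville property fails, there are uniformly bounded $f_n$ with $\operatorname{Cov}(f_n(X_n),f_n(Y_n))\not\to0$.* Note that this covariance is the variance of the conditional expectation of $f_n(X_n)$ given the retained steps.

Suppose that $f$ is bounded, harmonic and nonconstant. Then $\operatorname{Var}f(X_j)>0$ for some $j$. For $n\ge j$, the covariance is at least $(1-\rho)^j\operatorname{Var}f(X_j)$.

Suppose instead that $\varphi:\Gamma_0\to\mathbb Z$ is onto. Then $\varphi(X_q)$ is nonconstant, and its covariance with $\varphi(Y_q)$ is at least $(1-\rho)^q\operatorname{Var}\varphi(X_q)>0$. By the central limit theorem, for $q\mid n$ we may take $f_n$ to be the indicator that $\varphi$ exceeds $\mathbb E\varphi(X_n)$.

Part 4 now follows from Theorem 1(a), and part 1 from Theorem 1(c). Part 3 follows from Theorem 1(b), the two obstructions, and the fact that entropy noise sensitive walks are Liouville [BB, Theorem 1.2].

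For part 2, assume (T). Apply Proposition 6(i) to the word length $\Phi=|\cdot|$. The conditional variance is bounded, so $\mathbb E|X_{k(r+1)}|-\mathbb E|X_{kr}|\lesssim\sqrt{\varepsilon_r}$. Summing recovers the bound $\mathbb E|X_n|\lesssim\sqrt{nh_n}$ of [EK]. For every $\delta>0$, the growth hypothesis and Jensen's inequality give

$$h_n\le O(\log n)+C_\delta+\delta(\mathbb E|X_n|)^{4/5}\le O(\log n)+C_\delta+C\delta(nh_n)^{2/5}.$$

Thus $h_n=o(n^{2/3})$, and part 1 applies. Finally, $G$ is a torsion group whose balls have size at most $\exp(Cr^{0.768})$ [B]. ∎

## 5. The entropy of the Grigorchuk group

Entropy upper bounds for self-similar groups use subadditivity over the two subtrees [BV, K]. We show that on $G$ this step loses only $O(\log n)$.

**Lemma 8.** Let $(Z_n,Z_n')$ be a random walk on $G\times G$. Suppose that its step law has finite support, containing $(e,e)$ and generating a subgroup $P$. Assume that $P$ projects onto the first factor and that $N=\{g:(g,e)\in P\}$ has finite index in $G$.

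If $H(Z_n)\le C_0\sqrt n$ for all $n$, then $I(Z_n;Z_n')\le C\log n$ for $n\ge2$. The constant $C$ depends only on $C_0$, the support, and a lower bound for the atoms.

*Proof.* Constants in this proof depend only on these data. The subgroup $N$ is normal. Write the steps as $(W_j,\omega_j)$, and call $\omega_j=e$ blank. Grouping steps into blocks changes the information by $O(1)$, so we may assume that the support of $W^\circ$ in Lemma 7 generates $N$.

Let $\nu$ be the law of $W_j$, let $S\ni e$ be its support, and put $\varepsilon_r=H(\nu^{r+1})-H(\nu^r)$. Then $\varepsilon_r\lesssim(r+1)^{-1/2}$, and Lemma 7 gives $\eta_j\lesssim j^{-1/2}$.

Choose $t$ such that $S^t$ meets every coset of $N$, and put $F=N\cap S^{t+1}(S^t)^{-1}$. As $G$ is torsion, we can choose $K>t$ such that $S^K$ contains all powers of elements of $F$.

We claim that, for independent $U\sim\lambda$, $W\sim\nu$, $V\sim\nu^{K-1+r}$ and $W^\circ$,

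$$I(W;UWV)\lesssim\xi^2,\qquad\text{where }\ \xi^2=I(W^\circ;UW^\circ)\,\varepsilon_r+\varepsilon_{\lfloor r/2\rfloor}^2.\tag{12}$$

Given (12), the chain rule and (5) finish the proof:

$$I(Z_n;Z_n')\lesssim1+\sum_{j=1}^n\Big(\frac1{\sqrt{j(n-j+1)}}+\frac1{n-j+1}\Big)\lesssim\log n.$$

To prove (12), take $\Phi$ with $\langle\Phi^2,\lambda\nu^{K+r}\rangle=1$, and put $\varphi(g)=\langle\Phi,\lambda g\nu^r\rangle$. For $w\in S$, the number $\mathbb E\Phi(UwV)$ is an average of values of $\varphi$ on $S^K$. By (4), it suffices to show that $\varphi$ has oscillation $O(\xi)$ on $S^K$.

By (3) and the triangle inequality, for $u\in F$ and $g\in S^K$ we have

$$\Delta(\lambda u,\lambda)^2\lesssim I(W^\circ;UW^\circ),\qquad\Delta(g\nu^r,\nu^r)^2+\Delta(\nu^rg,\nu^r)^2\lesssim\varepsilon_r.$$

*Step 1: $\varphi$ nearly descends to $G/N$.* For $u\in F$ and $g,ug\in S^K$, inequality (2) gives

$$\varphi(ug)-\varphi(g)=\varphi(u)-\varphi(e)+O(\xi).$$

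Summing over $g\in\langle u\rangle$ shows that $\varphi(u)-\varphi(e)=O(\xi)$. Hence $\varphi(ug)=\varphi(g)+O(\xi)$.

For $j>t$, every element of $S^j$ lies in $FS^{j-1}$. Two elements of $S^t$ in the same coset differ by left multiplication by an element of $F$. So, on $S^K$, the function $\varphi$ is within $O(\xi)$ of a function $\bar\varphi$ on $G/N$.

*Step 2: $\bar\varphi$ is nearly constant.* Put $\mathcal L\varphi(g)=\sum_s\nu(s)\varphi(gs)-\varphi(g)$. Let $r_1=\lfloor r/2\rfloor$ and $r_2=r-r_1$. Since $\nu$ commutes with $\nu^r$,

$$\mathcal L\varphi(g)-\mathcal L\varphi(e)=\sum_s\nu(s)\big\langle\Phi,(\lambda g\nu^{r_1}-\lambda\nu^{r_1})(\nu^{r_2}s-\nu^{r_2})\big\rangle.$$

For $g\in S^t$ and $s\in S$ we have $\lambda g\nu^rs\lesssim\lambda\nu^{K+r}$. So (2) bounds the display by $O(\xi)$ for $g\in S^t$.

Thus $\mathcal L\bar\varphi$ is constant up to $O(\xi)$. It has mean zero on $G/N$, so it is $O(\xi)$. The walk on the finite group $G/N$ is irreducible, so $\bar\varphi$ has oscillation $O(\xi)$. ∎

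We also need a lemma on time changes.

**Lemma 9.** Let $(\tau_i,S_i)_{i\ge1}$ be i.i.d., where $\tau_i$ is a positive integer and $S_i$ lies in a fixed finite subset of a group. Let $\tau_0\ge0$ be an independent integer variable, and suppose that all the $\tau_i$ have exponential tails. Put

$$Z_j=S_1\cdots S_j,\qquad J=\#\{j\ge1:\tau_0+\dots+\tau_j\le n\},\qquad j_\pm=\lfloor n/\mathbb E\tau_1\pm n^{2/3}\rfloor.$$

Then, for large $n$,

$$H(Z_{j_-})-C\log n\le H(Z_J)\le H(Z_{j_+})+C\log n.$$

The constants depend only on the tail bounds and the size of the finite set.

*Proof.* By Chernoff's bound, $j_-\le J<j_+$ with probability $1-O(1/n)$. The group elements involved take $e^{O(n)}$ values, so the exceptional event contributes $O(1)$ to the entropies below.

Put $T=\tau_0+\dots+\tau_{j_-}$. When $T\le n$, the variable $T$ and the pairs with index above $j_-$ determine $Z_{j_-}^{-1}Z_J$. Conditioning on them gives

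$$H(Z_J)+O(1)\ge H(Z_{j_-}\mid T)\ge H(Z_{j_-})-O(\log n).$$

Given $J=j<j_+$, the element $Z_{j+1}^{-1}Z_{j_+}$ is independent of $Z_{j+1}$. Hence $H(Z_{J+1}\mid J)\le H(Z_{j_+})+O(1)$, which gives the upper bound. ∎

*Proof of Theorem 4.* Consider the subgroups $A=\{e,a\}$ and $B=\{e,b,c,d\}$. The first-level stabilizer $\langle B,aBa\rangle$ embeds in $G\times G$ by the standard recursion

$$\psi(b)=(a,c),\qquad\psi(c)=(a,d),\qquad\psi(d)=(e,b),$$

where conjugation by $a$ swaps the coordinates. On $B$ write $\psi=(\psi_0,\psi_1)$. Then $\psi_0:B\to A$ is onto and $\psi_1$ is an automorphism of $B$.

The image of $\psi$ projects onto $G$ and contains $(b,e)$. The quotient of $G$ by the normal closure of $b$ is a torsion group generated by two involutions, so it is finite. Thus the image of $\psi$ satisfies the hypotheses on $P$ in Lemma 8.

**Reduction.** Cut the sequence of steps at the start of each run of $a$'s. The products of the pieces are i.i.d. with a law $\nu_0=\alpha_0\beta_0$, where $\alpha_0$ and $\beta_0$ have full support on $A$ and $B$. The initial segment and the last incomplete piece take boundedly many values. By Lemma 9, it suffices to prove $H(\nu_0^n)\asymp\sqrt n$. Let $\theta>0$ be a lower bound for the atoms of $\alpha_0$ and $\beta_0$.

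**Renormalization.** Given $\nu_j=\alpha_j\beta_j$, cut the $\nu_j$-walk before each step whose $A$-letter is $a$. The pieces are $ay_1,ay_2,\dots$, with $y_i\in B$ independent of law

$$\bar\beta_j=\sum_{i\ge1}\alpha_j(a)\alpha_j(e)^{i-1}\beta_j^{\,i}.$$

Two consecutive pieces have mean total length $1/p_j$, where $p_j=\alpha_j(a)/2$. Their image is

$$\psi(ay_1ay_2)=\big(\psi_1(y_1)\psi_0(y_2),\ \psi_0(y_1)\psi_1(y_2)\big).\tag{13}$$

Let $\alpha_{j+1}$ and $\beta_{j+1}$ be the images of $\bar\beta_j$ under $\psi_0$ and $\psi_1$. The second coordinate of (13) has law $\nu_{j+1}$, and so does the inverse of the first.

All atoms of all $\alpha_j,\beta_j$ are at least $\theta$. The law of (13) has support independent of $j$ and atoms at least $\theta^2$. So the constants below are uniform in $j$.

Let $\delta_j\le1-4\theta$ be the largest modulus of a nontrivial Fourier coefficient of $\beta_j$. Then

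$$\delta_{j+1}\le\alpha_j(a)\delta_j+\alpha_j(e)\delta_j^2\le(1-4\theta^2)\delta_j.$$

Hence $\alpha_j,\beta_j$ converge exponentially fast to the uniform measures $u_A,u_B$, and $p_j\to1/4$ exponentially fast.

**Upper bound.** Write $H_j(t)=H(\nu_j^{\lfloor t\rfloor})$. Lemma 9 and subadditivity give, for large $n$,

$$H_j(n)\le2H_{j+1}(p_jn+n^{2/3})+C\log n.\tag{14}$$

Fix a large $M$, a starting index $j$, and a sign. Put $n_0=n>M$ and $n_{i+1}=\lfloor p_{j+i}n_i\pm n_i^{2/3}\rfloor$. Stop at the first $l$ with $n_l\le M$. The ratios $n_{i+1}/n_i$ lie in $[\theta/4,3/4]$, and their deviations from $1/4$ have bounded sum. Consequently

$$n_l\ge\theta M/4,\qquad4^l\asymp n/M,\qquad\sum_{i<l}2^i\log n_i\lesssim2^l\log M,$$

with constants independent of $M$ and $j$. Iterating (14) gives $H_j(n)\lesssim\sqrt n$, uniformly in $j$.

**Lower bound.** Lemma 8 now applies uniformly to the walks with steps (13). Together with Lemma 9, it gives

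$$H_j(n)\ge2H_{j+1}(p_jn-n^{2/3})-C\log n.$$

Iterating,

$$H_0(n)\ge2^l\big(H_l(\theta M/4)-C\log M\big),\tag{15}$$

with $C$ independent of $M$.

Let $H_\infty$ be the entropy function of $u_Au_B$. Since $G$ has superpolynomial growth, the convolution powers of the symmetric measure $u_Bu_Au_B$ decay superpolynomially in sup norm [W, §14]. We have $(u_Au_B)^t=u_A(u_Bu_Au_B)^{t-1}$ for $t\ge2$, so $H_\infty(t)/\log t\to\infty$.

Fix $M$ with $H_\infty(\theta M/4)\ge C\log M+2$. As $n\to\infty$, we have $l\to\infty$ and $H_l(\theta M/4)\to H_\infty(\theta M/4)$. So (15) gives $H_0(n)\ge2^l\gtrsim\sqrt n$ for large $n$. ∎

For these walks, Theorem 1(c) now gives $\|\pi_n-\mu_n\otimes\mu_n\|_1=O(n^{-1/4}\sqrt{\log n})$.

## 6. A third obstruction: proof of Theorem 3

We build a walk whose endpoint retains many short strings of steps. A noised copy shares one of these strings, while an independent copy does not.

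We use a form of reverse hypercontractivity [MOS], and include a proof.

**Lemma 10.** Let $(\kappa_i,\tilde\kappa_i)_{i\le n}$ be independent pairs in a finite set $\Omega^2$. Suppose that each pair has uniform marginals and gives every point probability at least $\delta>0$. There is $C=C(\delta)$ such that, for all $E,\tilde E\subset\Omega^n$,

$$\mathbb P(\kappa\in E,\tilde\kappa\in\tilde E)\ge\big(\mathbb P(\kappa\in E)\,\mathbb P(\tilde\kappa\in\tilde E)\big)^C.$$

*Proof.* Let $P_i$ be the law of the $i$-th pair and $u$ the uniform law. Given laws $\sigma,\tilde\sigma$ on $\Omega$, put $t=\|\sigma-u\|_1+\|\tilde\sigma-u\|_1$.

If $t\le\delta$, couple them by $\tau=P_i+(\sigma-u)\otimes u+u\otimes(\tilde\sigma-u)$. Then $D(\tau\|P_i)\le\chi^2(\tau\|P_i)\le t^2/\delta$. Otherwise take $\tau=\sigma\otimes\tilde\sigma$, for which $D(\tau\|P_i)\le\log(1/\delta)$. In both cases, Pinsker's inequality gives

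$$D(\tau\|P_i)\le C\big(D(\sigma\|u)+D(\tilde\sigma\|u)\big).$$

Couple the uniform laws on $E$ and $\tilde E$ one coordinate at a time, using this coupling for their conditional laws. The resulting law $Q$ is carried by $E\times\tilde E$. By the chain rule,

$$-\log\mathbb P(\kappa\in E,\tilde\kappa\in\tilde E)\le D\Big(Q\,\Big\|\bigotimes_iP_i\Big)\le-C\log\big(\mathbb P(\kappa\in E)\,\mathbb P(\tilde\kappa\in\tilde E)\big).\qquad∎$$

### The walk

Let $K=D_\infty\times D_\infty$, generated by involutions $s,t$ in the first factor and $s',t'$ in the second. Its Cayley graph is the square lattice. Put $\mathbb A=\mathbb Z/2^{300}\mathbb Z$ and $\Lambda=\mathbb A\wr K$.

Let $\mathcal O$ be the orbit of $o=1^\infty$ under the right action of $G$. Its Schreier graph is a half-line with endpoint $o$, up to loops and multiple edges [BG]. Define

$$\Gamma=\Big(\bigoplus_{x\in\mathcal O}\Lambda_x\Big)\rtimes G,\qquad g\lambda_xg^{-1}=\lambda_{xg^{-1}},$$

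where each $\Lambda_x$ is a copy of $\Lambda$.

A step is built from four independent variables $(\beta,\kappa,\alpha,\alpha')$:

- $\beta$ equals $e$ with probability $1/2$, and each of $a,b,c,d$ with probability $1/8$;
- $\kappa$ is uniform on $\{s,t,s',t'\}$;
- $\alpha$ and $\alpha'$ are uniform on $\mathbb A$.

The step is $\beta$ if $\beta\ne e$, and $\alpha\kappa\alpha'\in\Lambda_o$ otherwise. Its law is symmetric and generating. It is aperiodic because $a^2=bcd=e$.

Put $g_i=\beta_1\cdots\beta_i$. Call $i$ a *lamp time at the site $x$* if $\beta_i=e$ and $xg_i=o$. At each site, the lamp times drive a simple random walk on $K$. This walk adds independent uniform elements of $\mathbb A$ at both ends of each edge it crosses.

Let $L_x$ be the number of lamp times at $x$ up to time $n$. Only the $n+1$ sites nearest $o$ can have $L_x>0$.

The chain $xg_i$ is symmetric and recurrent. Its expected number of visits to $o$ by time $n$ is $O(\sqrt n)$, uniformly in $x$ [W, Corollary 14.6]. Markov's inequality and the strong Markov property give $\mathbb P(L_x>n^{0.6})\le2\exp(-n^{0.1}/C)$. Hence

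$$\mathbb P\big(\max_xL_x\le n^{0.6}\big)\to1.\tag{16}$$

### The walk is Liouville

Let $R=\#\{x:L_x>0\}$. Counting each point $og_i^{-1}$ at its last occurrence gives

$$\mathbb ER\le\sum_{i\le n}\mathbb P(og_j\ne o\text{ for }1\le j\le n-i)=o(n).$$

Given $R$, there are at most $\binom{n+1}{R}^2$ possible vectors $(L_x)$, so this vector has entropy $o(n)$. Also $H(g_n)=o(n)$, because $G$ has subexponential growth.

The walk on $\Lambda$ is Liouville because its base walk is recurrent [KV]. For each $\delta>0$, its entropy after $L$ steps is therefore at most $\delta L+C_\delta$. It follows that $h_n\le o(n)+\delta n+C_\delta\mathbb ER$. Thus $h_n=o(n)$.

### No finite-index subgroup maps onto $\mathbb Z$

It suffices to show that every homomorphism $\varphi:N\to\mathbb Z$ vanishes when $N$ is normal of finite index in $\Gamma$.

Fix $x\in\mathcal O$. Since $\mathcal O$ is infinite, some $g\in N\cap G$ moves $x$. For $\lambda\in\Lambda$, the commutator $\lambda_xg\lambda_x^{-1}g^{-1}$ lies in $N$ and acts on $\Lambda_x$ as conjugation by $\lambda_x$. So the restriction of $\varphi$ to $N\cap\Lambda_x$ is invariant under conjugation by $\Lambda_x$.

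The transfer therefore extends a positive multiple of this restriction to a homomorphism $\Lambda_x\to\mathbb Z$. That homomorphism is zero, since $\Lambda$ is generated by torsion elements. Thus $\varphi$ vanishes on each $N\cap\Lambda_x$. As $G$ is torsion, every element of $N$ has a positive power in $\bigoplus_x(N\cap\Lambda_x)$. Hence $\varphi=0$.

### The test

Let $\ell=\lfloor(\log_2n)/100\rfloor$, and let $v_j=stst\cdots$ have length $j$. An element $\gamma\in\Gamma$ has a lamp configuration $\phi:\mathcal O\times K\to\mathbb A$. Let $\mathcal W(\gamma)$ be the set of words

$$\big(\phi(x,zv_1),\dots,\phi(x,zv_{\ell-1})\big),\qquad(x,z)\in\mathcal O\times K,$$

that have no zero letter. We test whether the two endpoints share such a word.

**Independent copies.** Condition on all the variables $\beta$ and $\kappa$. Each walk touches at most $2n$ lamps. These are independent and uniform, and all other lamps are zero. The probability of a common word is at most $4n^2\,2^{-300(\ell-1)}=O(1/n)$.

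**Noised copies.** Realize the noise by resampling whole quadruples, and mark the variables of the second walk with tildes. Divide time into $\lfloor n/\ell\rfloor$ windows of length $\ell$.

Call a window a *candidate* if $\beta_i=\tilde\beta_i=e$ throughout it. Since $\rho\le1/2$, windows are candidates independently with probability at least $4^{-\ell}\ge n^{-0.02}$. So with probability tending to $1$ there are at least $n^{0.97}$ candidates.

Each candidate takes place at one site for the first walk and one site for the second. By (16), with probability tending to $1$, greedy selection gives a family $\mathcal J$ of at least $n^{0.37}/2$ candidates whose first sites are distinct and whose second sites are distinct.

From now on, condition on sequences $\beta,\tilde\beta$ for which such a family exists. The remaining data at different times are independent. Each time is resampled with conditional probability at least $\rho/8$, so Lemma 10 applies to the pairs $(\kappa_i,\tilde\kappa_i)$ with $\delta=\rho/128$. Each time inside a candidate is retained with conditional probability at least $1/2$.

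For $J\in\mathcal J$, let $E_J$ be the event that both of the following hold.

1. No time in $J$ is resampled, the letters $\kappa_i$ for $i\in J$ spell $v_\ell$, and $\alpha_i'+\alpha_{i+1}\ne0$ whenever $i,i+1\in J$.
2. In each of the two walks, the $\ell-1$ interior points of the segment crossed during $J$ are visited at no other time up to $n$.

On $E_J$, the word $(\alpha_i'+\alpha_{i+1})$ belongs to $\mathcal W(X_n)\cap\mathcal W(Y_n)$.

Condition 1 has probability at least $2^{-\ell}4^{-\ell}2^{-\ell}\ge n^{-0.04}$. Given condition 1, condition 2 depends only on the letters $\kappa,\tilde\kappa$ outside $J$. For one walk, it asks that two independent planar walks avoid the interior of the segment for at most $n$ steps. These two walks are the future and the reversed past, started from the two ends of the segment.

We check that planar simple random walk from $0$ avoids $\{(-j,0):1\le j<\ell\}$ for $n$ steps with probability $\gtrsim1/(\ell\log n)$. Fix a large integer $M$. By gambler's ruin, with probability at least $1/(M\ell+1)$ the walk reaches distance $M\ell$ while its first coordinate stays nonnegative.

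The potential kernel is nonnegative, harmonic off the origin, and equal to $\frac2\pi\log|z|+O(1)$ [LL, §4.4]. By optional stopping, for large $M$ the walk then leaves the disc of radius $n$ before entering the disc of radius $\ell$ with probability $\gtrsim1/\log n$. Leaving that disc takes more than $n$ steps in total, which proves the estimate.

Lemma 10 now gives $\mathbb P(E_J)\ge n^{-0.04}(\log n)^{-C}$. So $T=\sum_{J\in\mathcal J}\mathbf 1_{E_J}$ satisfies $\mathbb ET\to\infty$, uniformly in the conditioning.

By the choice of $\mathcal J$, the data at any one time affect at most two of the events $E_J$. Each nonconstant Hoeffding component of $T$ therefore comes from at most two indicators. Hence

$$\operatorname{Var}T\le2\sum_J\operatorname{Var}\mathbf 1_{E_J}\le2\,\mathbb ET,$$

and $\mathbb P(T=0)\le2/\mathbb ET\to0$.

The event of sharing a word thus has $\pi_n$-probability tending to $1$ and $\mu_n\otimes\mu_n$-probability tending to $0$. This proves Theorem 3. ∎
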